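# The Iwahori–Hecke algebra and a compactified stack of L-parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We enlarge the stack of unipotent L-parameters of a split group by letting Frobenius degenerate in a toroidal compactification of the dual group. We prove that the categorical correspondence conjectured by Hellmann extends over the boundary. The derived endomorphism algebra of the extended coherent Springer sheaf is the *finite* Iwahori–Hecke algebra, and allowing poles recovers the affine one with its Cartan filtration. The results hold over $\mathbb Z[q,(1-q)^{-1}]$, hence in every characteristic, at roots of unity $q\ne1$, and at $q=0$.

## 1. Introduction

Let $\mathbb G$ be a split reductive group over a non-archimedean local field $F$ with residue field $\mathbb F_q$. We write $G$ for its *dual* group. The unipotent L-parameters form the quotient by $G$ of
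$$\{(\varphi,N)\in G\times\mathfrak g\mid N\varphi=q\varphi N\}.$$
Hellmann [He] conjectured that the derived category of the Iwahori–Hecke algebra embeds into the derived category of sheaves on this stack, compatibly with parabolic induction and Whittaker models. Over an algebraically closed field of characteristic zero, the embedding was constructed by Ben-Zvi–Chen–Helm–Nadler [BCHN] and by Zhu [Zh]. It has been extended to further Bernstein blocks [Zh, HSX] and to certain coefficients of characteristic $\ell\neq p$ [Zh, DF].

Two things are invisible on this stack. The first is the subgroup $K=\mathbb G(\mathcal O_F)$. Representations of $\mathbb G(\mathbb F_q)$ give sheaves by compact induction, but this functor is far from full, and the stack does not display the support of a Hecke operator. The second is monodromy with integral $p$-adic coefficients, although the conjecture was motivated by $p$-adic Galois representations. If $q$ is topologically nilpotent and $\varphi$ is invertible, the equation forces $N=0$. We show that both are recovered by adding a boundary.

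We now describe the results. Let $R=\mathbb Z[q,(1-q)^{-1}]$ with $q$ an indeterminate, and work over a noetherian $R$-algebra $\Lambda$. Fix $T\subset B\subset G$, with Weyl group $W$. Let $\Sigma$ be a finite, smooth, $W$-stable fan in $X_*(T)_{\mathbb R}$. We assume that each cone lies in a Weyl chamber and that the toric scheme $\bar T$ is quasi-projective. The fan $\{0\}$ is allowed.

The fan defines a toroidal embedding $\bar G$ of $G$. For $G$ adjoint and $\Sigma$ the fan of Weyl chambers, this is the wonderful compactification. The expression $N\varphi-q\varphi N$ is a logarithmic vector field on $\bar G$. We take its derived zero locus over the semistable part of $\bar G$ and divide by $G$. This gives a stack $\mathfrak X_G$ with a map $\chi:\mathfrak X_G\to\bar T/W$, whose part over $T/W$ is Hellmann's stack. For a parabolic $P\supset B$ with Levi quotient $M$ there are maps
$$\mathfrak X_M\xleftarrow{\ \alpha_P\ }\mathfrak X_P\xrightarrow{\ \beta_P\ }\mathfrak X_G .$$
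All functors are derived, and we put $\mathcal S=\mathcal S_G=\beta_{B*}\mathcal O$.

On the other side let $\mathcal H_0$ be the finite Hecke algebra of $W$, with $(T_s+1)(T_s-q)=0$. The Bernstein relations make $\bar{\mathcal H}=\bar{\mathcal H}_G=\mathcal O_{\bar T}\otimes\mathcal H_0$ a sheaf of algebras on $\bar T/W$. We write $\mathrm{Perf}$ for perfect complexes of right modules, and $\mathrm{Coh}$ for complexes with bounded coherent cohomology.

**Theorem 1.1.** *For every split reductive $G$, every $\Sigma$ and every $\Lambda$, there is an exact, fully faithful functor*
$$R_G:\mathrm{Perf}(\bar{\mathcal H}_G)\longrightarrow\mathrm{Coh}(\mathfrak X_G),\qquad \bar{\mathcal H}_G\longmapsto\mathcal S_G .$$
*It is linear over $\bar T/W$ and commutes with restriction to open subsets of $\bar T/W$. Moreover:*

(i) *There are isomorphisms $R_G(-\otimes_{\bar{\mathcal H}_M}\bar{\mathcal H}_G)\cong\beta_{P*}\alpha_P^*R_M(-)$, transitive in $P$.*

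(ii) *If $\sum_{w\in W}q^{\ell(w)}$ is invertible in $\Lambda$, then $R_G(\mathrm{sgn}\otimes_{\mathcal H_0}\bar{\mathcal H})\cong\mathcal O_{\mathfrak X_G}$.*

For $\Sigma=\{0\}$ this gives a proof of Hellmann's conjecture for the principal block (Remark 5.1). The new phenomena appear for complete fans. Let $\Pi\subset X^*(T)_{\mathbb R}$ be a $W$-stable lattice polytope whose normal fan is refined by $\Sigma$. Such a $\Sigma$ exists for every $\Pi$ by [CHS]. Then $\Pi$ defines a divisor $D_\Pi$ supported on the boundary.

**Theorem 1.2.** *Assume that $\Sigma$ is complete.*

(i) *We have $R\mathrm{End}(\mathcal S)=\mathcal H_0$. Hence there is a fully faithful functor*
$$\mathrm{Perf}(\mathcal H_0)\longrightarrow\mathrm{Coh}(\mathfrak X_G).$$
*Followed by restriction to the interior, it is induction to the affine Hecke algebra followed by the functor of Theorem 1.1 for $\Sigma=\{0\}$.*

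(ii) *We have $R\mathrm{Hom}(\mathcal S,\mathcal S(D_\Pi))=\bigoplus_{\nu\in\Pi\cap X^*(T)}e^\nu\mathcal H_0$. If $q$ is the residue cardinality and $q^{\pm1/2}\in\Lambda$, this is the space of Iwahori–Hecke operators supported on $\bigcup_{\nu\in\Pi}K\nu(\varpi)K$.*

So the Cartan decomposition is measured by the order of poles.

**Corollary 1.3.** *Let $k$ be a field.*

(i) *If $q(q-1)\ne0$ in $k$, the thick subcategory of $D^b(k[\mathbb G(\mathbb F_q)])$ generated by $k[\mathbb G(\mathbb F_q)/\mathbb B(\mathbb F_q)]$ embeds fully faithfully into $\mathrm{Coh}(\mathfrak X_G)$.*

(ii) *If $k$ has characteristic $p$, so do the perfect complexes over the mod $p$ Hecke algebra of $(\mathbb G(\mathbb F_q),\mathbb B(\mathbb F_q))$.*

To our knowledge the stack $\mathfrak X_G$, Theorem 1.2 and the case of non-invertible $q$ are new. There are two limitations. We prove nothing about Hellmann's conjecture for the other Bernstein blocks. And when $q$ is not invertible, $\mathcal H_0$ is the Hecke algebra of the finite group, but our affine algebra is the Bernstein form and not the Iwahori–Matsumoto form.

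Several ideas come from elsewhere. Modules over $\bar{\mathcal H}$ are modelled on the compactified category of representations of Bezrukavnikov–Kazhdan [BK]. The semistable locus of $\bar G$ was studied by He–Starr [HS]. For $q=1$ and regular $N$, the zero locus of our vector field is Bălibanu's compactified centralizer [Ba]. For $\mathrm{GL}_n$, a relation of a similar kind between the finite Hecke category and Hilbert schemes was proposed in [GNR].

The proof has two steps. First, a weight argument shows that the derived endomorphisms of $\mathcal S$ form a vector bundle on $\bar T$. This is an integral and logarithmic form of the "spectral geometric lemma" (see [BMK] and the references there). Second, we identify the algebra in codimension one, in the spirit of [GKV], by a version of Hellmann's computation at regular semisimple parameters. We use neither the Kazhdan–Lusztig isomorphism nor Bezrukavnikov's equivalence.

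## 2. Spaces of L-parameters

In Sections 2–4 everything is defined over $R$. Let $\Phi$ be the set of roots and $\Phi^+$ the set of roots of $B=TU$. Every root extends to a morphism $e^\alpha:\bar T\to\mathbb P^1$.

### 2.1. Basic properties

By a *chart* we mean a cone $\sigma\in\Sigma$ together with a positive system $\Phi_\sigma^+$ such that $e^{-\alpha}$ is regular on the affine toric scheme $T_\sigma$ for all $\alpha\in\Phi_\sigma^+$. Let $U_\sigma^\pm$ be the unipotent groups with roots $\pm\Phi_\sigma^+$. We use the following standard result (see [BrK, §§6.1–6.2] over a field and [Li] over $\mathbb Z$).

**Theorem 2.1.** *There is a smooth separated $G\times G$-scheme $\bar G$ of finite type, containing $G$ as a dense open subscheme, with the following properties.*

(a) *For every chart, multiplication extends to an open immersion of $\Omega_\sigma=U_\sigma^-\times T_\sigma\times U_\sigma^+$ into $\bar G$. The $T_\sigma$ glue to an embedding of $\bar T$, and the translates of the $\Omega_\sigma$ cover $\bar G$.*

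(b) *On each geometric fibre, intersection with $\bar T$ is a bijection from the $G\times G$-orbits to the $W$-orbits of $T$-orbits.*

(c) *Fix a positive system. On each geometric fibre, the complement of the corresponding charts $\Omega_\sigma$ is the closure of $G\smallsetminus U_\sigma^-TU_\sigma^+$.*

Let $V$ be the Weyl module of a regular dominant weight $\lambda$. If $\Phi_\sigma^+=w\Phi^+$, then $(u,t,u')\mapsto e^{-w\lambda}(t)\,utu'$ extends to a morphism $\Omega_\sigma\to\mathrm{End}(V)$ whose diagonal entry of weight $w\lambda$ is $1$. By equivariance we obtain $r:\bar G\to\mathbb P(\mathrm{End}\,V)$. By (c), the non-vanishing locus of this entry is exactly the union of the charts with positive system $w\Phi^+$.

The *semistable locus* $G^\circ\subset\bar G$ is the open set where $r$ is not nilpotent. It is stable under conjugation. For a parabolic $Q\supset T$, let $Q^\circ$ be the closure of $Q$ in $G^\circ$.

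**Lemma 2.2.** *The projection $B\to T$ extends to $\tau:B^\circ\to\bar T$, and*
$$\tau^{-1}(T_\sigma)=B^\circ\cap\Omega_\sigma=(U_\sigma^-\cap B)\times T_\sigma\times(U_\sigma^+\cap B).$$

*Proof.* The right-hand side is the closure of $B$ in $\Omega_\sigma$. On it $r$ is triangular with a non-zero diagonal entry, so it lies in $G^\circ$.

Conversely, let $x\in B^\circ$. Then $r(x)$ is triangular, with a scalar $x_\mu$ on the diagonal block of each weight $\mu$. Write $m\mu=\sum m_w\,w\lambda$ with integers $m_w\geq0$ of sum $m>0$. The identity $x_\mu^m=\prod x_{w\lambda}^{m_w}$ holds on $B$, hence on $B^\circ$. As $r(x)$ is not nilpotent, some $x_{w\lambda}$ is non-zero. So the charts cover $B^\circ$, and their projections glue to $\tau$.

Finally, $r(x)$ and $r(\tau(x))$ have the same diagonal. Hence $\tau(x)\in T_\sigma$ implies $x\in\Omega_\sigma$. ∎

Put $\tilde G=G\times^BB^\circ$. The conjugation map $\pi:\tilde G\to G^\circ$ is proper with dense image, hence surjective. We also write $\tau$ for the map $\tilde G\to\bar T$.

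**Lemma 2.3.** *There is a $G$-invariant morphism $\chi:G^\circ\to\bar T/W$ such that $\chi\circ\pi$ is induced by $\tau$.*

*Proof.* Let $\tilde G\to G'\to G^\circ$ be the Stein factorization. By Theorem 2.1(b), $\tau$ maps a geometric fibre of $\pi$ into a union of $W$-conjugate $T$-orbits. This union is affine, so $\tau$ contracts the connected components of the fibre. Thus $\tau$ factors through $G'$.

The scheme $G'$ is the normalization of $G^\circ$ in the function field of $\tilde G$, which is Galois with group $W$. Hence $W$ acts on $G'$ with quotient $G^\circ$. The map $G'\to\bar T$ is $W$-equivariant because it is so generically. ∎

Let $\bar T^{\rm rs}\subset\bar T$ be the open set where $e^\alpha\neq1$ for all roots $\alpha$. We use the same superscript for the open sets lying over it.

**Lemma 2.4.** *We have $[B^{\circ,\rm rs}/B]=[\bar T^{\rm rs}/T]$ and $[G^{\circ,\rm rs}/G]=[\bar T^{\rm rs}/N_G(T)]$.*

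*Proof.* At a point of $T_\sigma$, the derivative of conjugation along $\mathfrak g_\alpha$ is $e^{-\alpha}-1$ if $\alpha\in\Phi_\sigma^+$, and $1-e^\alpha$ otherwise. These are units on $T_\sigma^{\rm rs}$.

Conjugation $U\times T_\sigma^{\rm rs}\to\tau^{-1}(T_\sigma^{\rm rs})$ is a $T$-equivariant map of affine spaces over $T_\sigma^{\rm rs}$, both with weights $\Phi^+$. It is an isomorphism to first order along the zero section. By the graded Nakayama lemma it is an isomorphism. This proves the first claim, and gives $\tilde G^{\rm rs}=G/T\times\bar T^{\rm rs}$.

The same derivative shows that $\pi$ is étale on this open set. Being proper, it is finite étale over $G^{\circ,\rm rs}$, of degree $|W|$. It is invariant under the free action of $W$ on $G/T\times\bar T^{\rm rs}$, so it is a $W$-torsor. ∎

### 2.2. The derived stacks

Let $P\supset B$ be a parabolic. The map $P\times^BB^\circ\to P^\circ$ is proper with dense image, so the $P$-conjugates of the charts cover $P^\circ$. The closure of $P$ in $\Omega_\sigma$ is $(U_\sigma^-\cap P)\times T_\sigma\times(U_\sigma^+\cap P)$. Hence $P^\circ$ is smooth and its boundary has relative normal crossings. Its logarithmic tangent bundle $\mathcal T_P$ is a subbundle of $\mathcal T_G|_{P^\circ}$.

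Left and right translation by $N\in\mathfrak p$ give logarithmic vector fields $N\varphi$ and $\varphi N$. Let $X_P$ be the derived zero locus of the section
$$\mathsf s(\varphi,N)=N\varphi-q\varphi N$$
of $\mathcal T_P$ on $P^\circ\times\mathfrak p$, and put $\mathfrak X_P=[X_P/P]$. The same definition applies to every parabolic containing $T$. There is a closed immersion $X_P\to X_G$, so $\beta_P$ is proper. For $\Sigma=\{0\}$ these are the derived stacks of [He, §2].

We need coordinates. Write $U_\sigma^\pm$ as products of root groups, with coordinates $x_\alpha$. Let $n_\alpha$ and $n_i$ be the coordinates on $\mathfrak g_\alpha$ and $\mathfrak t$. On $\Omega_\sigma$, a frame of $\mathcal T_G$ is given by right translation along $\mathfrak g_\alpha$ for $\alpha\in\Phi_\sigma^+$, and left translation along $\mathfrak t$ and the other $\mathfrak g_\alpha$. Let $\mathsf s_\alpha,\mathsf s_i$ be the components of $\mathsf s$.

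Let $Q$ be $G$ or a Borel subgroup containing $T$, with set of roots $\Phi_Q$. Over $\Omega_\sigma\cap G^\circ$, the scheme $X_Q$ is given by the dg algebra
$$\mathcal A_Q=\mathcal O(T_\sigma)[x_\alpha,n_\alpha,n_i]\otimes\textstyle\bigwedge(\epsilon_\alpha,\epsilon_i),\qquad d\epsilon_\bullet=\mathsf s_\bullet,\qquad\alpha\in\Phi_Q. \tag{2.1}$$
The map $\mathcal A_G\to\mathcal A_Q$ kills the variables indexed by $\alpha\notin\Phi_Q$. The variables $x_\alpha,n_\alpha,\epsilon_\alpha$ have $T$-weight $-\alpha$. Where all $x_\alpha$ vanish, we have
$$\mathsf s_i=(1-q)n_i,\qquad \mathsf s_\alpha=f_\alpha n_\alpha,\qquad f_\alpha=\begin{cases}e^{-\alpha}-q,&\alpha\in\Phi_\sigma^+,\\ 1-qe^\alpha,&\alpha\notin\Phi_\sigma^+.\end{cases}\tag{2.2}$$

The fan $\Sigma$ also satisfies our assumptions for the Levi quotient $M$ of $P$. Let $B_M$ be the image of $B$ in $M$.

**Lemma 2.5.** *The projection $P\to M$ induces a morphism $\alpha_P:\mathfrak X_P\to\mathfrak X_M$ over $\bar T/W$ of finite Tor-dimension, and $\mathfrak X_B=\mathfrak X_P\times_{\mathfrak X_M}\mathfrak X_{B_M}$. In particular $\beta_{P*}\alpha_P^*\mathcal S_M=\mathcal S_G$.*

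*Proof.* On each chart, $P\to M$ extends to a smooth map which is the identity on $T_\sigma$. By equivariance we get a smooth morphism $P^\circ\to\bar M$ and a surjection from $\mathcal T_P$ onto the pullback of $\mathcal T_M$. It maps $B^\circ$ to $B_M^\circ$, hence $P^\circ$ to $M^\circ$.

The preimage of $B_M^\circ$ is smooth, closed, and contains $B$ as a dense open subset. So it equals $B^\circ$. Likewise $\mathfrak b$ and $\mathcal T_B$ are the preimages of $\mathfrak b_M$ and $\mathcal T_{B_M}$.

Thus the ambient schemes form a cartesian square, as do the total spaces of the bundles and the classifying stacks of the groups. In each square the map from the $P$-corner to the $M$-corner is smooth. Taking derived intersections of $\mathsf s$ with the zero section gives the cartesian square. It also shows that $X_P\to X_M$ is quasi-smooth, hence of finite Tor-dimension. The last assertion follows by proper base change. ∎

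The same proof applies with $B$ replaced by any parabolic between $B$ and $P$.

**Remark 2.6.** Let $\Sigma$ be complete and $q=p^f$. A pair $(\varphi,N)\in B(E)\times\mathfrak u(E)$ over a $p$-adic field $E$ with $N\varphi=q\varphi N$ extends to an $\mathcal O_E$-point of $X_B$ after conjugation. Indeed, $\tau(\varphi)$ extends to $\bar T(\mathcal O_E)$, and conjugation by $T(E)$ makes all $x_\alpha,n_\alpha$ integral. So non-zero monodromy has integral models in $\mathfrak X_G$, and these specialize into the boundary.

## 3. Modules over the Iwahori–Hecke algebra

Let $\mathcal H=\bigoplus_w R[X^*(T)]\,T_w$ be the affine Hecke algebra in Bernstein's presentation [Lu]. For a simple root $\alpha$ with reflection $s$, the relation is
$$T_sf-s(f)T_s=(q-1)\partial_\alpha f,\qquad\partial_\alpha f=\frac{f-s(f)}{1-e^{-\alpha}}.$$
On $\mathcal H\otimes_{\mathcal H_0}\mathrm{sgn}=R[X^*(T)]$, the element $T_s$ acts by
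$$T_s=\frac{q-1}{1-e^{-\alpha}}-\frac{1-qe^{\alpha}}{1-e^{\alpha}}\,s=(q-e^{-\alpha})\partial_\alpha-1.\tag{3.1}$$
This embeds $\mathcal H$ into $L\rtimes W$, where $L$ is the function field of $T$.

The function $(1-e^{-\alpha})^{-1}$ on $\bar T$ has its poles along the divisor $e^\alpha=1$. This divisor is the closure of $\ker\alpha$, on which $s$ acts trivially. Hence $\partial_\alpha$ preserves $\mathcal O(Y)$ for every $W$-stable open $Y\subset\bar T$. By the Bernstein relation,
$$\bar{\mathcal H}(Y)=\bigoplus_w\mathcal O(Y)\,T_w=\bigoplus_wT_w\,\mathcal O(Y)\subset L\rtimes W$$
is a subalgebra acting on $\mathcal O(Y)$. This defines the sheaf $\bar{\mathcal H}$.

For the rest of this section and the next, fix a non-empty $W$-stable affine open $Y=\mathrm{Spec}\,A$ of $\bar T$. Such open sets cover $\bar T$.

Let $\mathfrak r$ be a prime of $A^W$ of height at most one. We call $\mathfrak r$ *regular* if the points above it lie in $\bar T^{\rm rs}$. Otherwise each such point is a generic point of some $\ker\alpha\subset T$. Its residue field then has characteristic zero, $q$ is transcendental over the coordinates of the point, and its inertia group in $W$ is $\{1,s_\alpha\}$.

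**Lemma 3.1.** (i) *If $\mathfrak r$ is regular, then $\bar{\mathcal H}(Y)_{\mathfrak r}=\bigoplus_w I_w\,w$, where the ideal $I_w\subset A_{\mathfrak r}$ is locally generated by $\prod_{\alpha\in\Phi^+\smallsetminus w\Phi^+}f_\alpha$.*

(ii) *Otherwise $\bar{\mathcal H}(Y)_{\mathfrak r}=\mathrm{End}_{A^W_{\mathfrak r}}(A_{\mathfrak r})$.*

*Proof.* (i) The function $(q-1)/(1-e^{-\alpha})$ is regular on $\bar T^{\rm rs}$. So we may replace the basis $T_w$ by the products, along reduced words, of the operators $\frac{1-qe^\alpha}{1-e^\alpha}s_\alpha$. These products are
$$\prod_{\alpha\in\Phi^+\smallsetminus w\Phi^+}\frac{1-qe^\alpha}{1-e^\alpha}\cdot w .$$
On $T_\sigma^{\rm rs}$ each factor is a unit times $f_\alpha$.

(ii) All $q-e^{-\alpha}$ are units. By (3.1) the algebra contains $\partial_\alpha$ for simple $\alpha$. Hence it contains $W$, and then $\partial_\alpha$ for every root.

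After strict henselization of $A^W_{\mathfrak r}$, the ring $A_{\mathfrak r}$ becomes a product of discrete valuation rings $A_j$, permuted transitively by $W$. Each has a basis $1,\,1-e^{-\alpha}$ for some root $\alpha$. We have $\partial_\alpha1=0$, and $\partial_\alpha(1-e^{-\alpha})=1+e^\alpha$ is a unit. So $A_j$ and $\partial_\alpha$ generate $\mathrm{End}(A_j)$. Together with $W$, these generate all endomorphisms of the product. ∎

## 4. Endomorphisms of the Springer sheaf

In this section all stacks are restricted to the part over $Y/W$, and $X=X_G$. The ring $A$ acts on $\mathcal O_{X_B}$ through $\tau$, and hence on $\mathcal S$.

### 4.1. Weights

For $\Phi'\subset\Phi^+$ let $C(\Phi')$ be the monoid generated by $-\Phi'$. It has no invertible elements other than $0$.

**Lemma 4.1.** *Let $B'=TU'$ be the intersection of $B$ with a Borel subgroup containing $T$, and let $\Phi'$ be its set of roots. Let $E$ be a bounded below complex of $B'$-representations whose cohomology has weights in $C(\Phi')$. Then $R\Gamma(B',E)$ is the weight zero part of $E$.*

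*Proof.* We may assume that $E$ is a single representation. Then $R\Gamma(B',E)$ is the weight zero part of the Hochschild complex $E\otimes\mathcal O(U')^{\otimes\bullet}$. The weights of $\mathcal O(U')$ lie in $C(\Phi')$, and its weight zero part is $R$. So we obtain the constant cosimplicial module on the weight zero part of $E$. ∎

**Lemma 4.2.** *Let $Q$ be $G$ or a Borel subgroup containing $T$. Put*
$$\Phi'=\Phi^+\cap\Phi_Q,\qquad\Delta=\Phi_Q\smallsetminus\Phi^+,\qquad\kappa=\sum_{\alpha\in\Delta}\alpha .$$
*The weights of $\mathrm{Ext}^*_X(\mathcal O_{X_B},\mathcal O_{X_Q})$ lie in $\kappa+C(\Phi')$. The part of weight $\kappa$ is an invertible $A$-module placed in degree $|\Delta|$.*

*Proof.* The local Ext sheaves are modules over $\mathcal O_{X_B}$, which is affine over $\bar T$. So the assertion is local on $\bar T$. By Lemma 2.2 it suffices to prove it for $\mathrm{Ext}^*_{\mathcal A_G}(\mathcal A_B,\mathcal A_Q)$ over $\mathcal O(T_\sigma)$.

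Let $y$ run through the variables $x_\alpha,n_\alpha$ with $\alpha<0$. For $\alpha<0$ the function $\mathsf s_\alpha$ vanishes on $B^\circ\times\mathfrak b$. So $\mathsf s_\alpha=\sum_ya_{\alpha y}\,y$ with $T$-homogeneous coefficients. Following Tate [Ta], adjoin to $\mathcal A_G$ exterior variables $\delta_y$ of degree $-1$ and divided power variables $\theta_\alpha$ $(\alpha<0)$ of degree $-2$, with
$$d\delta_y=y,\qquad d\theta_\alpha=\epsilon_\alpha-\sum_ya_{\alpha y}\delta_y .$$
This is a semi-free resolution of $\mathcal A_B$. To see this, take $d\theta_\alpha$ as a variable in place of $\epsilon_\alpha$. The pairs $(\theta_\alpha,d\theta_\alpha)$ then cancel, and what remains is the Koszul resolution of $\mathcal A_B$ on the regular sequence $(y)$.

Therefore the Ext groups are the cohomology of
$$E=\mathcal A_Q\otimes\textstyle\bigwedge(\eta_y)\otimes R[\xi_\alpha:\alpha<0],\qquad\deg\eta_y=1,\quad\deg\xi_\alpha=2 .$$
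Up to signs, the differential is
$$d_{\mathcal A_Q}+\sum_yy\,\eta_y+\sum_{\alpha<0}\xi_\alpha\epsilon_\alpha+\sum_{\alpha,y}\xi_\alpha a_{\alpha y}\frac{\partial}{\partial\eta_y}.$$
The variables $\eta_{x_\alpha},\eta_{n_\alpha},\xi_\alpha$ have weight $\alpha$.

Filter $E$ by giving every $\xi_\alpha$ level $1$, every $\epsilon_\alpha$ with $\alpha\in\Delta$ level $-1$, and all other variables level $0$. The differential does not decrease the level, and the filtration is finite in each degree. On the associated graded complex the differential is
$$\sum_i\mathsf s_i\frac\partial{\partial\epsilon_i}+\sum_{\alpha\in\Phi'}\mathsf s_\alpha\frac\partial{\partial\epsilon_\alpha}+\sum_{\alpha\in\Delta}\big(x_\alpha\eta_{x_\alpha}+n_\alpha\eta_{n_\alpha}+\xi_\alpha\epsilon_\alpha\big).$$
The last sum is the Koszul cochain differential on the polynomial variables $x_\alpha,n_\alpha,\xi_\alpha$ with $\alpha\in\Delta$. Its cohomology is generated by
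$$z=\prod_{\alpha\in\Delta}\eta_{x_\alpha}\eta_{n_\alpha}\epsilon_\alpha,$$
which has degree $|\Delta|$ and weight $\kappa$. Hence
$$\mathrm{gr}\,E\simeq z\cdot\mathcal A_{B\cap Q}\otimes\textstyle\bigwedge(\eta_{x_\alpha},\eta_{n_\alpha})_{\alpha\in\Psi}\otimes R[\xi_\alpha]_{\alpha\in\Psi},$$
where $\Psi=\Phi\smallsetminus(\Phi^+\cup\Phi_Q)$, and $\mathcal A_{B\cap Q}$ is given by (2.1) with $\alpha\in\Phi'$.

The set $\Psi$ is $-\Phi'$ or empty. So all weights lie in $\kappa+C(\Phi')$. The part of weight $\kappa$ is $z\cdot\mathcal O(T_\sigma)[n_i]\otimes\bigwedge(\epsilon_i)$, with $d\epsilon_i=(1-q)n_i$ by (2.2). As $1-q$ is a unit, it is quasi-isomorphic to $z\cdot\mathcal O(T_\sigma)$. Both statements pass from $\mathrm{gr}\,E$ to $E$. ∎

**Proposition 4.3.** *The complexes $R\mathrm{Hom}(\mathcal O,\mathcal S)$, $R\mathrm{Hom}(\mathcal S,\mathcal O)$ and $R\mathrm{Hom}(\mathcal S,\mathcal S)$ on $\mathfrak X_G$ are concentrated in degree zero. The first is $A$. The other two are projective right $A$-modules, of rank $1$ and $|W|$.*

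*Proof.* The first complex is $R\Gamma(B,R\Gamma(X_B,\mathcal O))$. By (2.1), (2.2) and Lemma 4.1 it equals $A$.

Let $a:[X/B]\to[X/G]$ be the projection and put $\mathcal F=\mathcal O_{X_B}$, so that $\mathcal S=a_*\mathcal F$. The map $a$ is smooth and proper. Its upper shriek is $a^!=a^*\otimes\omega[|\Phi^+|]$, where $\omega$ has weight $2\rho$. Thus
$$R\mathrm{Hom}(\mathcal S,\mathcal O)=R\Gamma\big(B,R\mathrm{Hom}_X(\mathcal F,\mathcal O_X)\otimes\omega\big)[|\Phi^+|].$$
Lemma 4.2 for $Q=G$, where $\kappa=-2\rho$, and Lemma 4.1 give the claim for this complex.

Similarly $R\mathrm{Hom}(\mathcal S,\mathcal S)=R\mathrm{Hom}_{[X/B]}(\mathcal F,a^!a_*\mathcal F)$. By base change, $a^*a_*\mathcal F$ is the direct image of a pullback of $\mathcal F$ to $[(X\times G/B)/B]$. Filter this pullback by supports along the Schubert varieties. The graded pieces are the local cohomologies along the cells $BwB/B$.

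Fix $w$, and put $Q=wBw^{-1}$ and $B'=B\cap Q$. The normal bundle of the cell comes from the $B'$-module $\mathfrak n=\mathfrak g/(\mathfrak b+\mathrm{Lie}\,Q)$, whose weights are $-\Phi'$. The local cohomology has an exhaustive filtration by the order of pole. The functor $R\mathrm{Hom}(\mathcal F,-)$ commutes with uniformly bounded below filtered colimits. So the contribution of $w$ has an exhaustive filtration with graded pieces
$$R\Gamma\Big(B',\ R\mathrm{Hom}_X(\mathcal O_{X_B},\mathcal O_{X_Q})\otimes(\mathrm{Sym}^m\mathfrak n^\vee)^\vee\otimes\det\mathfrak n\otimes\omega\Big)[|\Delta|],\qquad m\geq0 .$$
The weight of $\det\mathfrak n\otimes\omega$ is $-\kappa$. By Lemma 4.2 all weights of the coefficients lie in $C(\Phi')$, and weight zero occurs only for $m=0$. By Lemma 4.1 each $w$ contributes an invertible $A$-module in degree zero. All of this is linear for the action of $A$ on the first argument $\mathcal F$. ∎

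### 4.2. Codimension one

The algebra $\mathrm{End}(\mathcal S)$ acts on $\mathrm{Hom}(\mathcal O,\mathcal S)=A$. Put
$$c=\prod_{\alpha>0}\frac{1-qe^{-\alpha}}{1-e^{-\alpha}}\in L .$$

**Proposition 4.4.** (i) *This action is faithful and identifies $\mathrm{End}(\mathcal S)$ with $\bar{\mathcal H}(Y)$.*

(ii) *There is a unique morphism $\mathrm{tr}:\mathcal S\to\mathcal O$ which, over the generic point of $Y/W$, induces $f\mapsto\sum_ww(cf)$ on global sections.*

*Proof.* The ring $A$ is a normal domain. The modules $\mathrm{End}(\mathcal S)$, $\mathrm{Hom}(\mathcal S,\mathcal O)$ and $\bar{\mathcal H}(Y)$ are finite projective over $A$. So it suffices to prove both statements after localizing at each prime $\mathfrak r$ of $A^W$ of height at most one.

*Let $\mathfrak r$ be regular.* By Lemma 2.4 and (2.2), $\mathfrak X_G=[Z/N_G(T)]$, where $Z$ is defined over $A_{\mathfrak r}$ by the equations $f_\alpha n_\alpha=0$ for $\alpha\in\Phi$. No two of the divisors $f_\alpha=0$ have a common component. So at each point of $\mathrm{Spec}\,A_{\mathfrak r}$ at most one $f_\alpha$ vanishes, and $Z$ is a classical scheme.

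The pullback of $\mathcal S$ to $Z$ is $\bigoplus_w\mathcal O_{Z_w}$, where $Z_w$ is defined by $n_\alpha=0$ for $\alpha\notin w\Phi^+$. Hence
$$\mathrm{End}(\mathcal S)_{\mathfrak r}=\bigoplus_w\mathrm{Hom}_Z(\mathcal O_{Z_w},\mathcal O_{Z_1})^T .$$
An element of the summand of $w$ sends $1$ to some $b\in A_{\mathfrak r}$, and acts on $A_{\mathfrak r}$ as $b\,w$. The only condition on $b$ is that $bn_\alpha=0$ on $Z_1$ for $\alpha\in\Phi^+\smallsetminus w\Phi^+$. This says that $b\in I_w$, and (i) follows from Lemma 3.1(i).

In the same way, $\mathrm{Hom}(\mathcal S,\mathcal O)_{\mathfrak r}=\mathrm{Hom}_Z(\mathcal O_{Z_1},\mathcal O_Z)^T$ is the ideal locally generated by $\prod_{\alpha<0}f_\alpha$. Its element $b$ induces $f\mapsto\sum_ww(bf)$. This ideal contains $c$, which proves (ii).

*Let $\mathfrak r$ not be regular.* We are then in the interior and in characteristic zero, and $1-q\,\mathrm{Ad}(\varphi)$ is invertible. So $X_G$ and $X_B$ are localizations of $G$ and $B$, and $\mathcal S$ is the direct image of $\mathcal O$ under the Grothendieck–Springer map. We claim that the canonical map
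$$\mathcal O_X\otimes_{A^W_{\mathfrak r}}A_{\mathfrak r}\longrightarrow\mathcal S\tag{4.1}$$
is an isomorphism.

Suppose first that the derived group is simply connected. Then $G\to T/W$ is flat with normal fibres [St], so $G\times_{T/W}T$ is normal. The map from $G\times^BB$ to it is proper and birational. Its higher direct images vanish by Grauert–Riemenschneider, because $G\times^BB$ has trivial canonical bundle. This gives the claim.

In general, choose a central isogeny $G_1\to G$ such that $G_1$ has simply connected derived group. At a point of its torus $T_1$ above $\mathfrak r$ we still have $e^\alpha=1$. So the inertia group is $\{1,s_\alpha\}$ both on $T_1$ and on $T$. Hence the kernel of the isogeny acts freely on $T_1/W$ above $\mathfrak r$. The map (4.1) for $G_1$ is then an étale base change of the one for $G$, and the claim follows.

By (4.1), every $A^W_{\mathfrak r}$-linear endomorphism of $A_{\mathfrak r}$ comes from $\mathrm{End}(\mathcal S)_{\mathfrak r}$. Faithfulness was already checked at the generic point. So (i) follows from Lemma 3.1(ii). Finally, $f\mapsto\sum_ww(cf)$ maps $A_{\mathfrak r}$ to $A^W_{\mathfrak r}$, since the simple poles along $e^\alpha=1$ cancel in pairs. By (4.1) this proves (ii). ∎

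## 5. The functor

### 5.1. Proofs of the main results

*Proof of Theorem 1.1.* The ring $R$ is regular of finite dimension, so $\Lambda$ has finite flat dimension over it. Hence $R\mathrm{Hom}$ between coherent complexes commutes with base change to $\Lambda$. By Propositions 4.3 and 4.4, the derived endomorphism algebra of $\mathcal S$ over $Y/W$ is the ordinary algebra $\bar{\mathcal H}(Y)\otimes_R\Lambda$.

Morita theory identifies perfect complexes over this algebra with the thick subcategory generated by $\mathcal S$. These identifications are compatible with shrinking $Y$. Both sides of the theorem are Zariski sheaves of stable $\infty$-categories on $\bar T/W$, so the identifications glue to a fully faithful functor $R_G$. By Lemma 2.3 the subring $A^W$ acts on $\mathcal S$ through $\chi$, which gives the linearity.

(i) It suffices to argue over $R$. By Lemma 2.5 the functor $\beta_{P*}\alpha_P^*$ sends $\mathcal S_M$ to $\mathcal S_G$. So it induces a homomorphism $\bar{\mathcal H}_M(Y)\to\bar{\mathcal H}_G(Y)$. Pullback of sections
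$$\mathrm{Hom}(\mathcal O,\mathcal S_M)\longrightarrow\mathrm{Hom}(\mathcal O,\beta_{P*}\alpha_P^*\mathcal S_M)$$
is equivariant for this homomorphism, and it is the identity of $A$. Both algebras act faithfully on $A$ by the formulas (3.1). So the homomorphism is the standard inclusion.

An exact functor on the perfect complexes over an algebra is determined by its value on the free module, together with the action of the algebra on that value. Here this value has a discrete endomorphism algebra, so no higher coherence data occur. This gives the isomorphism in (i). A natural transformation between such functors is determined by its value on the free module. Transitivity therefore reduces to transitivity of the base change isomorphisms in Lemma 2.5.

(ii) Put $P_W=\sum_wq^{\ell(w)}$. We may assume that $\Lambda=R[P_W^{-1}]$. Let $\iota:\mathcal O\to\mathcal S$ be the section $1$. The morphisms $\mathrm{tr}$ of Proposition 4.4 glue by uniqueness.

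We show that the function $\mathrm{tr}\circ\iota$ on $X_G$ is a unit. The group $\mathbb G_m$ acts by scaling $N$. It acts trivially over the generic point of $\bar T/W$, where $N=0$. So it fixes $\mathrm{tr}$, and the value of $\mathrm{tr}\circ\iota$ at $(\varphi,N)$ equals its value at $(\varphi,0)$. On $G^\circ\times\{0\}$ the function is generically $\sum_ww(c)$. By Macdonald's identity [Ma] this sum is $P_W$. So $\mathrm{tr}\circ\iota$ vanishes nowhere.

Thus $\mathcal O$ is a direct summand of $\mathcal S$, and $\mathcal O=R_G(e\bar{\mathcal H})$ for the idempotent $e=\iota(\mathrm{tr}\circ\iota)^{-1}\mathrm{tr}$. By (3.1) we have $T_s\iota=-\iota$. Hence $e=e_{\rm sgn}e$, where
$$e_{\rm sgn}=P_W^{-1}\sum_w(-1)^{\ell(w)}q^{\ell(w_0)-\ell(w)}T_w .$$
So $e\bar{\mathcal H}$ is a non-zero direct summand of $e_{\rm sgn}\bar{\mathcal H}=\mathrm{sgn}\otimes_{\mathcal H_0}\bar{\mathcal H}$. The latter is a line bundle on the connected scheme $\bar T$, so the two are equal. ∎

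*Proof of Theorem 1.2.* On $\bar T$, the divisor $D_\Pi$ has multiplicity $-\min_{\nu\in\Pi}\langle\nu,v\rangle$ along the boundary divisor of the ray with primitive generator $v$. These multiplicities are $W$-invariant, so they also define $D_\Pi$ on $\bar G$.

By Lemma 2.2 the two divisors have the same pullback to $B^\circ$. The projection formula gives $\mathcal S(D_\Pi)=R_G(\mathcal O(D_\Pi)\otimes_{\mathcal O_{\bar T}}\bar{\mathcal H})$. By Theorem 1.1,
$$R\mathrm{Hom}(\mathcal S,\mathcal S(D_\Pi))=R\Gamma(\bar T,\mathcal O(D_\Pi))\otimes\mathcal H_0 .$$
By Demazure's theorem [De], $\mathcal O(D_\Pi)$ has no higher cohomology, and its sections have the basis $e^\nu$ with $\nu\in\Pi\cap X^*(T)$. This proves the formula in (ii).

The case $\Pi=\{0\}$ gives $R\mathrm{End}(\mathcal S)=\mathcal H_0$. The functor in (i) is $R_G(-\otimes_{\mathcal H_0}\bar{\mathcal H})$, and its restriction over $T/W$ is $R_G(-\otimes_{\mathcal H_0}\mathcal H)$.

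It remains to compare $H'=\bigoplus_{\nu\in\Pi}e^\nu\mathcal H_0$ with the space $H''$ of operators supported on $\bigcup_{\nu\in\Pi}K\nu(\varpi)K$. As $\Pi$ is convex and $W$-stable, the Bernstein relation shows that $H'$ is an $\mathcal H_0$-bimodule. As the $T_s$ are invertible, the bimodule $H''$ is generated by the Iwahori–Matsumoto elements $T_{\nu(\varpi)}$ with $\nu\in\Pi$ dominant. These are units times $e^\nu$, so $H''\subset H'$. Both are direct summands of the $\Lambda$-module $\mathcal H\otimes_R\Lambda$, of rank $|W|\cdot|\Pi\cap X^*(T)|$. Hence they are equal. ∎

*Proof of Corollary 1.3.* The endomorphism algebra of $k[\mathbb G(\mathbb F_q)/\mathbb B(\mathbb F_q)]$ is $\mathcal H_0\otimes k$. If $q(q-1)\ne0$ in $k$, the order of $\mathbb B(\mathbb F_q)$ is invertible. The module is then projective and generates a copy of $\mathrm{Perf}(\mathcal H_0\otimes k)$. In characteristic $p$ we have $1-q=1$. So Theorem 1.2(i) applies in both cases. ∎

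**Remark 5.1.** Take $\Sigma=\{0\}$, let $q$ be the residue cardinality, and let $\Lambda$ be a field of characteristic zero containing $q^{1/2}$. The anti-involution fixing $T_s$ and $e^\nu$ exchanges left and right modules and respects induction. The module induced from $\mathrm{sgn}$ is the Iwahori component of the Gelfand–Graev representation for a Whittaker datum adapted to $K$ [CS]. Passing to ind-completions as in [He, §3.2], Theorem 1.1 becomes Hellmann's conjecture for the principal block.

### 5.2. Calculation of an example

Let $G=\mathrm{PGL}_2$ over a field of characteristic different from $2$, with $q\neq\pm1$. Then $\bar G$ is the projective space of $2\times2$ matrices, $G^\circ$ is the complement of the nilpotent conic, and $\bar T/W=\mathbb P^1$.

The direct image of $\mathcal O_{\bar T}$ is $\mathcal O\oplus\mathcal O(-1)$. With respect to the two idempotents of $\mathcal H_0$, we get
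$$\bar{\mathcal H}\cong\begin{pmatrix}\mathcal O&\mathcal O(-1)\\ \mathcal O(-1)&\mathcal O\end{pmatrix}.$$
By the formulas of Lemma 3.1, the product of the off-diagonal entries vanishes at the two points $e^\alpha=-1$ and $e^{\pm\alpha}=q$. The second point supports the Steinberg component, and it moves to the boundary as $q$ tends to $0$.

On the interior, the sheaves attached to the trivial and Steinberg representations of $\mathrm{SL}_2(\mathbb F_q)$ have non-zero morphisms in both directions, as in Hellmann's calculation for $\mathrm{GL}_2$. On $\mathfrak X_G$ they are orthogonal, because $R\Gamma(\mathbb P^1,\mathcal O(-1))=0$.
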